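# Crofton identities and the shape of the length function on hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the length of a simple closed geodesic on a hyperbolic surface with cusps or boundary as an explicit positive combination of its intersection numbers with orthogeodesics. For cusped surfaces, the same identities yield a system of equations whose set of positive solutions is exactly Teichmüller space. Together with a version for closed surfaces, they determine the regularity of length as a function on measured laminations. This extends the McShane–Rivin picture of the once-punctured torus to all orientable surfaces of finite type.

## 1. Introduction

The length of a measured lamination depends real analytically on the hyperbolic metric. Thurston [Th, §7] asked how it behaves when the metric is fixed and the lamination varies. He answered this to first order (see also [Bo2]), and Mirzakhani [Mi] proved that length is convex in train track coordinates.

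The one case which is understood in depth is the once-punctured torus, where length is a norm on the plane. McShane and Rivin [MR1, MR2] found that its unit ball has a corner in every rational direction, and stated that it is flat to infinite order in the other directions. The corners were studied further in [SV, Ga]. Recently Doan, Li and Nguyen [DLN] corrected and completed the picture. The order of flatness is infinite outside a set of directions of dimension zero, it is $1$ on a residual set, and every intermediate order occurs. By summing over the corners, Hines [Hi] obtained the identity
$$
\prod_{\alpha}\left(\coth\frac{\ell(\alpha)}{2}\right)^{i(\alpha,\gamma_1)+i(\alpha,\gamma_2)+i(\alpha,\gamma_3)}=e^{\frac{\ell(\gamma_1)+\ell(\gamma_2)+\ell(\gamma_3)}{2}},
$$
where $\alpha$ ranges over simple closed geodesics and the $\gamma_j$ pairwise intersect once.

These results rely on the Farey graph and the Fricke trace relation, or on Aubry–Mather theory for the torus. To our knowledge, neither the identity nor the description of the unit ball had an analogue when the space of laminations has dimension greater than two. We provide both.

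Our identities resemble Crofton's formula, with the integral over all geodesics replaced by a sum. The index set is due to Basmajian, Parlier and Tan [BPT]. Assign a positive integer, called a grade, to each boundary element of a surface $X$. This choice $\vec k$ determines a set $\mathcal O'_{\vec k}$ of *prime* orthogeodesics, which does not depend on the metric, and a subsurface $V_{\vec k}(X)$, the *concave core*. A prime orthogeodesic $\mu$ from $\alpha$ to $\beta$ has an associated closed geodesic $\gamma_\mu$, in the class of $\alpha^{k_\alpha}*\mu*\beta^{k_\beta}*\mu^{-1}$. Definitions are recalled in Section 2.

**Theorem 1.1.** *Let $X$ have cusps or geodesic boundary. Every closed geodesic $\gamma\subset V_{\vec k}(X)$ satisfies*
$$
\ell(\gamma)=\sum_{\mu\in\mathcal O'_{\vec k}} w(\mu)\, i(\mu,\gamma),\qquad w(\mu)=\log\frac{a^2+b^2+c^2+2abc-1}{c^2-1},
$$
*where $a=\cosh\frac{k_\alpha\ell(\alpha)}{2}$, $b=\cosh\frac{k_\beta\ell(\beta)}{2}$ and $c=\cosh\frac{\ell(\gamma_\mu)}{2}$.*

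An interior simple closed geodesic lies in every concave core, and any interior closed geodesic lies in one of them. When all boundary elements are cusps, the identity reads
$$
\ell(\gamma)=\sum_{\mu\in\mathcal O'_{\vec k}}2\,i(\mu,\gamma)\log\coth\frac{\ell(\gamma_\mu)}{4}.
$$
The curves $\gamma_\mu$ themselves lie in the concave core, so their lengths satisfy a closed system of equations with topological coefficients. This system has no other positive solutions.

**Theorem 1.2.** *Positive numbers $(l_\mu)_{\mu\in\mathcal O'_{\vec k}}$ satisfy*
$$
l_\mu=\sum_{\nu\in\mathcal O'_{\vec k}}2\,i(\nu,\gamma_\mu)\log\coth\frac{l_\nu}{4}\qquad\text{for all }\mu \tag{1}
$$
*if and only if there is a marked hyperbolic structure $X$, with every boundary element a cusp, such that $l_\mu=\ell_X(\gamma_\mu)$ for all $\mu$. The structure $X$ is unique.*

Hyperbolic length functions have been characterized before, by trace or cross-ratio relations [Bo1, Lu, MGT]. No such relation is assumed here, and the proof consists of deriving one from (1).

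Closed surfaces also satisfy an identity of this kind, with less explicit weights.

**Theorem 1.3.** *Let $X$ be an orientable hyperbolic surface of finite type, closed or not. There are weights $\omega(\sigma)\ge0$ on its closed geodesics and $\varepsilon>0$ such that $\sum_\sigma\omega(\sigma)e^{\varepsilon\ell(\sigma)}<\infty$ and*
$$
\ell(\lambda)=\sum_\sigma\omega(\sigma)\,i(\sigma,\lambda)
$$
*for every measured lamination $\lambda$.*

We now return to Thurston's question. Let $X$ have genus $g$ and $n$ boundary elements, with $D=6g-6+2n>0$. Let $C_\tau\subset\mathbb R^D$ be the open cone of positive weights on a maximal birecurrent train track, in coordinates where the integral weights form $\mathbb Z^D$. The *order of flatness* of $\ell$ at $v\in C_\tau$ is
$$
\operatorname{ord}(v)=\liminf_{r\to0}\frac{\log\Delta(v,r)}{\log r},\qquad \Delta(v,r)=\max_{|h|\le r}\big(\ell(v+h)+\ell(v-h)-2\ell(v)\big).
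$$
By convexity, the order is infinite exactly when $\ell(v+h)=\ell(v)+d\ell_v(h)+O(|h|^N)$ for every $N$. Let $W_v(r)$ be the total weight of the curves $\sigma$ in Theorem 1.3 for which $i(\sigma,\cdot)$ is not linear on the ball $B(v,r)$.

**Theorem 1.4.** *The length function on $C_\tau$ has the following properties.*

1. *Its distributional Hessian is a measure carried by countably many rational hyperplanes.*
2. *At every point, $\operatorname{ord}(v)=1+\liminf_{r\to0}\dfrac{\log W_v(r)}{\log r}$.*
3. *The order is infinite outside a set of Hausdorff dimension at most $D-1$.*
4. *Points of non-differentiability are dense, and the order is $1$ on a residual set.*
5. *Every order in $[1,\infty]$ is attained on a dense set.*

**Organization.**

Section 2 contains the setup. In Section 3 we attach a box of geodesics to each lift of a prime orthogeodesic. In Section 4 we show that these boxes partition the geodesics crossing $\gamma$ and compute their measures, which proves Theorem 1.1. Theorem 1.2 is proved in Section 5. Section 6 treats closed surfaces and the decay of the weights, and Section 7 treats the shape of the length function.

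## 2. Setup and notation

### 2.1. Surfaces and holes

Let $\Sigma$ be an oriented surface of genus $g$ with $n$ boundary elements and negative Euler characteristic. Let $X=\mathbb H/\Gamma$ be a complete hyperbolic structure in which each boundary element is a cusp (of length $0$) or a closed geodesic with its funnel attached. Closed geodesics are assumed non-peripheral, and measured laminations have compact support in the interior of the convex core.

The Liouville measure $\mathcal L=dx\,dy/(x-y)^2$ on unoriented geodesics of $\mathbb H$ gives the geodesics crossing a segment a mass equal to its length [Bo1].

A *hole* is a lift of a boundary element. We view it as a subset of $\partial\mathbb H$: either a parabolic fixed point, or the closed interval cut off by a lift of a boundary geodesic. Holes are pairwise disjoint and, when $n\geq1$, their union is dense. For a hole $P$, the positive direction gives a linear order $<_P$ on $\partial\mathbb H\setminus P$. We write $(x,y)$ for the open positive arc from $x$ to $y$.

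### 2.2. Prime orthogeodesics and concave cores

The notions in this subsection come from [BPT]. Until Section 6 we assume $n\ge1$ and fix positive integers $\vec k=(k_1,\dots,k_n)$ with
$$
2-2g-\sum_i\Big(1-\frac1{2k_i}\Big)\le0 .
$$
This only excludes a pair of pants with two grades equal to $1$.

A *model surface* $M$ is a closed hyperbolic or Euclidean orbifold with cone angles $\pi/k_i$, whose regular part is identified with $X$. An orthogeodesic is *prime* if its homotopy class contains a geodesic segment of $M$ that meets the cone points only at its ends. This is one of the equivalent descriptions in [BPT, Theorem 1.2], and we use it as the definition. The set $\mathcal O'_{\vec k}$ consists of the *unoriented* prime orthogeodesics.

For a hole $P$ of grade $k$, take the generator of its stabilizer that moves $\partial\mathbb H\setminus P$ in the positive direction, and let $A_P$ be its $k$-th power. Thus $A_{hP}=hA_Ph^{-1}$ for $h\in\Gamma$.

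The concave core is the complement of the natural collars of the boundary elements. For a cusp of grade $k$, the collar is the horoball of boundary length $2/k$. We only need the following description, which is [BPT, Proposition 3.4] read in $\mathbb H$ and may also be taken as a definition:

*A closed geodesic lies in $V_{\vec k}(X)$ if and only if no lift $\tilde\gamma$ crosses $A_P\tilde\gamma$ for any hole $P$.*

### 2.3. Notation

| Object | Section | Notation |
|---|---|---|
| Liouville measure | 2.1 | $\mathcal L$ |
| Peripheral element of a hole | 2.2 | $A_P$ |
| Completed universal cover of the model | 3.1 | $Z$ |
| Direction of $S$ seen from $P$ | 3.1 | $\theta_P(S)$ |
| Box of an edge | 3.2 | $\mathcal B(e)$ |
| Orbifold universal cover and its marked points | 5.1 | $\Pi$, $\mathcal P$ |

## 3. Edges, shadows and boxes

### 3.1. The model seen from a hole

Let $Z$ be the metric completion of the universal cover of the regular part of $M$. The added points correspond to the holes. The space $Z$ is a simply connected complex with finitely many shapes of triangles, and the link of each hole is a line. It is therefore CAT(0) [BH, II.5].

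We write $[R,S]$ for the geodesic of $Z$ between two holes. An *edge* is such a geodesic with no hole in its interior. The edges correspond to the lifts of prime orthogeodesics, and every $[R,S]$ is a finite concatenation of edges.

Parametrize the link of $P$ by angle, oriented so that $A_P$ moves it forward. Let $\theta_P(S)\in\mathbb R$ be the initial direction of $[P,S]$.

**Lemma 3.1.** *Let $R$ and $S$ be holes different from $P$.*

*(a) $\theta_P(A_PS)=\theta_P(S)+\pi$.*

*(b) $P\in[R,S]$ if and only if $|\theta_P(R)-\theta_P(S)|\ge\pi$.*

*(c) If $R<_PS$, then $\theta_P(R)\le\theta_P(S)$.*

*Proof.* Part (a) is the choice of cone angle. Part (b) holds because local geodesics of $Z$ are geodesics. For (c), suppose $\theta_P(S)<\theta_P(R)$. Then $[P,R]$ and $[P,S]$ meet only at $P$. Pushing them off their interior holes gives disjoint arcs in $\mathbb H$ from $P$ to $R$ and from $P$ to $S$. Their far ends are in the order in which they leave $P$, so $S<_PR$. ∎

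If a geodesic of $\mathbb H$ with endpoints outside a hole $T$ crosses its image under $A_T$, then its endpoints can be labelled so that $A_T\eta<_T\xi$. This is an open condition, so the lemma gives
$$
T\in[R,S]\quad\text{for all holes } R,S \text{ close enough to } \eta,\xi. \tag{2}
$$

### 3.2. Shadows

Let $e=[P,Q]$ be an edge, and put
$$
A=A_P,\qquad B=A_Q,\qquad g_+=BA,\qquad g_-=B^{-1}A^{-1}.
$$

**Proposition 3.2.** *The elements $g_\pm$ are hyperbolic and non-peripheral. Let $\xi_\pm$ be their attracting and $\eta_\pm$ their repelling fixed points. Then*
$$
\xi_+,\ Q,\ \xi_-,\ \eta_-,\ P,\ \eta_+
$$
*are in positive cyclic order. A hole $S$ satisfies $Q\in[P,S]$ if and only if $S\subset(\xi_+,\xi_-)$. A hole $R$ satisfies $P\in[R,Q]$ if and only if $R\subset(\eta_-,\eta_+)$.*

*Proof.* For $j\in\mathbb Z$, set $P_{2j}=g_+^jP$ and $P_{2j+1}=g_+^jQ$. Since $P_2=BP$ and $A_{P_2}=BAB^{-1}$, we have
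$$
P_{j+1}=A_{P_j}P_{j-1},\qquad A_{P_j}A_{P_{j-1}}=g_+
$$
for $j=1,2$, and hence for all $j$. The edges $[P_j,P_{j+1}]$ thus form a geodesic line in $Z$, with angle exactly $\pi$ at each hole. We call it the *chain* of $e$.

The element $g_+$ translates along the chain, so it fixes no hole. It is therefore hyperbolic and non-peripheral, its fixed points lie in no hole, and $P_j\to\xi_+$ as $j\to\infty$. By (c) we have $P_{j-1}<_{P_j}P_m$ for all $m>j$, so
$$
P_{j-1}<_{P_j}\xi_+ . \tag{3}
$$

We claim that $\theta_Q(S)\ge\theta_Q(P)+\pi$ if and only if $\xi_+<_QS$. If $\xi_+<_QS$, then $P_m<_QS$ for large $m$, and (c) gives the inequality. Conversely, suppose the inequality holds and $S<_Q\xi_+$. Then for $j=1$,
$$
P_{j-1}<_{P_j}S<_{P_j}\xi_+\qquad\text{and}\qquad P_j\in[P_{j-1},S].
$$
Whenever this holds for some $j$, (c) shows that $\theta_{P_j}(S)-\theta_{P_j}(P_{j-1})\in[0,\pi]$, and (b) shows that the difference is $\pi$. So $[P_j,S]$ begins with $[P_j,P_{j+1}]$. By (3) at $j+1$, the points $P_{j+1},P_j,S,\xi_+$ are in positive cyclic order, and the statement holds for $j+1$. The segment $[P,S]$ then contains a ray, which is absurd. This proves the claim.

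The mirror argument shows that $\theta_Q(S)\le\theta_Q(P)-\pi$ if and only if $S<_Q\xi_-$. With (b), this proves the assertion about $S$. Exchanging $P$ and $Q$ replaces $(g_+,g_-)$ by $(g_-^{-1},g_+^{-1})$, which gives the assertion about $R$. No hole lies in both arcs, so they are disjoint, and the cyclic order follows. ∎

We call $(\xi_+,\xi_-)$ and $(\eta_-,\eta_+)$ the *shadows* of $e$. The *box* $\mathcal B(e)$ is the set of geodesics of $\mathbb H$ with one endpoint in each shadow. By the proposition, $[R,S]$ contains $e$ exactly when $R$ and $S$ lie one in each shadow.

Identify $\partial\mathbb H$ with $\mathbb R/\mathbb Z$, and let $\tilde A,\tilde B$ be the lifts of $A,B$ to $\mathbb R$ that have fixed points. Each moves the points outside its hole forward by less than one turn. Since $Ag_+A^{-1}=g_-^{-1}$, we have $A\xi_+=\eta_-$ and $B\eta_-=\xi_+$. Hence
$$
\tilde B\tilde A\,\xi_+=\xi_++1. \tag{4}
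$$

### 3.3. Geodesics of the concave core

**Lemma 3.3.** *Let $\tilde\gamma$ be a lift of a closed geodesic in $V_{\vec k}(X)$. If it separates the ends of an edge, then it separates the two shadows of that edge. Consequently, a geodesic of $Z$ contains at most one edge whose ends are separated by $\tilde\gamma$.*

*Proof.* Label the endpoints $x,y$ of $\tilde\gamma$ so that $P,x,Q,y$ are in positive order, and lift them so that $x<y<x+1$. As $\tilde\gamma$ crosses neither $A\tilde\gamma$ nor $B\tilde\gamma$, we have
$$
y\le\tilde Ax\qquad\text{and}\qquad x+1\le\tilde By.
$$
Thus $\tilde B\tilde Ax-1\ge x$. By (4), the map $\tilde B\tilde A-1$ is the lift of $g_+$ that has fixed points. It moves the arc $(\xi_+,\eta_+)$ strictly backward, so $x\in[\eta_+,\xi_+]$. Exchanging $P$ and $Q$ gives $y\in[\xi_-,\eta_-]$.

For the last statement, the holes before the edge lie in one shadow and the holes after it lie in the other. ∎

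The axis of $g_+$ is a lift of $\gamma_\mu$, where $\mu$ is the projection of $e$.

**Lemma 3.4.** *For prime $\mu$, the curve $\gamma_\mu$ lies in $V_{\vec k}(X)$. Moreover, $i(\gamma_\mu,\gamma)=2\,i(\mu,\gamma)$ for every closed geodesic $\gamma\subset V_{\vec k}(X)$.*

The first statement also appears in [BPT, §4], with a sketch of proof.

*Proof.* Suppose the axis of $g_+$ crosses its image under $A_T$. Applying (2) to holes of the chain gives $T=P_j$ for some $j$. Applying it again gives $P_j\in[P_{j-1},S]$ for all holes $S$ near $\xi_+$. By Proposition 3.2, these holes lie in an arc with endpoint $\xi_+$. This is impossible, since holes accumulate on $\xi_+$ from both sides.

By Lemma 3.3, a lift of $\gamma$ separates the ends of exactly one edge of the chain if it crosses the axis, and of none otherwise. A period of the chain consists of two lifts of $\mu$. ∎

## 4. Proof of the identity

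### 4.1. The partition

As in the identities of Basmajian [Ba] and Bridgeman [Br], we decompose a set of known measure into pieces indexed by orthogeodesics.

Let $\tilde\gamma$ be a lift of $\gamma\subset V_{\vec k}(X)$. Let $\mathcal G$ be the set of geodesics crossing it, and $\mathcal E$ the set of edges whose ends it separates.

*Claim 1: The boxes $\mathcal B(e)$, for $e\in\mathcal E$, are disjoint subsets of $\mathcal G$.*

*Proof of Claim 1.* They lie in $\mathcal G$ by Lemma 3.3. If two of them meet, then by density of holes some $[R,S]$ contains both edges. By the same lemma, the edges coincide. ∎

*Claim 2: They cover $\mathcal G$ up to measure zero.*

*Proof of Claim 2.* If $X$ has a funnel, the limit set has measure zero. Almost every geodesic of $\mathcal G$ then ends in two holes $R,S$ on opposite sides of $\tilde\gamma$. The segment $[R,S]$ contains some $e\in\mathcal E$, and the geodesic lies in $\mathcal B(e)$.

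Otherwise the geodesic flow is ergodic. Almost every geodesic of $\mathcal G$ enters the collars of two cusps $T,T'$ on opposite sides of $\tilde\gamma$, so it crosses its images under $A_T$ and $A_{T'}$. The segment $[T,T']$ contains some $e\in\mathcal E$. By (2), so does $[R,S]$ for all holes $R,S$ near the endpoints of the geodesic. The geodesic thus lies in the closure of $\mathcal B(e)$. Finally, the boundaries of the countably many boxes have measure zero. ∎

Now divide by the cyclic group generated by $\gamma$. The quotient of $\mathcal G$ has measure $\ell(\gamma)$, and each prime $\mu$ accounts for $i(\mu,\gamma)$ orbits in $\mathcal E$. Hence
$$
\ell(\gamma)=\sum_{\mu\in\mathcal O'_{\vec k}} i(\mu,\gamma)\,\mathcal L(\mathcal B(e_\mu)),
$$
where $e_\mu$ is any edge lifting $\mu$.

### 4.2. Computation of the weights

The box $\mathcal B(e)$ consists of the geodesics that separate the axes of $g_+$ and $g_-$. Let $\rho$ be the distance between these axes. Placing their endpoints at $\pm1$ and $\pm e^\rho$ gives
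$$
\mathcal L(\mathcal B(e))=\int_{-e^\rho}^{-1}\int_1^{e^\rho}\frac{dy\,dx}{(x-y)^2}=\log\cosh^2\frac\rho2 .
$$

Lift $A$ and $B$ to $\mathrm{SL}_2(\mathbb R)$ with traces $2a$ and $2b$. By (4), the eigenvalues of $BA$ are negative, so $\operatorname{tr}g_\pm=-2c$. The two axes are coherently oriented, and therefore
$$
\tfrac12\operatorname{tr}(g_+g_-^{-1})=c^2-(c^2-1)\cosh\rho .
$$
On the other hand, $A^2=2aA-I$ and $B^2=2bB-I$ give
$$
\tfrac12\operatorname{tr}(g_+g_-^{-1})=\tfrac12\operatorname{tr}(A^2B^2)=1-2a^2-2b^2-4abc.
$$
It follows that $(c^2-1)\cosh^2(\rho/2)=a^2+b^2+c^2+2abc-1$. This proves Theorem 1.1. ∎

### 4.3. The four-punctured sphere and the torus

On a sphere with four cusps and all grades $1$, the model is Euclidean. The prime orthogeodesics are the simple arcs between distinct cusps, and each simple closed geodesic is $\gamma_\mu$ for two of them. By Lemma 3.4, for simple $\gamma$ we get $\ell(\gamma)=\sum_\alpha2\,i(\alpha,\gamma)\log\coth(\ell(\alpha)/4)$.

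Passing to the commensurable once-punctured torus halves both lengths and intersection numbers. There the identity becomes
$$
\ell(\gamma)=\sum_\alpha2\,i(\alpha,\gamma)\log\coth\frac{\ell(\alpha)}2 .
$$
Adding three instances gives the product of Hines.

## 5. Solving the equations

By Theorem 1.1 and Lemma 3.4, every cusped structure gives a solution of (1). By Theorem 1.1 again, that solution determines all simple lengths, and so it determines the structure. It remains to build a structure from a given positive solution $(l_\mu)$.

The system (1) has the form of a thermodynamic Bethe ansatz (compare [GMN1, Appendix E]). We use ordered products of unipotent matrices that are unchanged when a wall is crossed, a device familiar from spectral networks [GMN2]. No result from that theory is needed.

### 5.1. Rows

Let $\Pi$ be the orbifold universal cover of $M$, a hyperbolic or Euclidean plane. Let $\mathcal P\subset\Pi$ be the preimage of the cone points. Each point of $\mathcal P$ is the center of a half-turn in the deck group.

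A *row* is a line through two points of $\mathcal P$. Because of the half-turns, $\mathcal P$ divides a row $L$ into segments which all project to the same prime $\mu$. We set
$$
\delta_L=\frac{l_\mu}{2},\qquad w_L=2\log\coth\frac{\delta_L}{2},\qquad d(x,y)=\frac12\sum_Lw_L\,|s_L(x)-s_L(y)|,
$$
where $s_L$ is $0$ on $L$ and $\pm1$ on its two sides. The function $d$ is invariant under the deck group, satisfies the triangle inequality, and is additive along lines.

**Lemma 5.1.** *If $P,Q$ are consecutive on a row $L$, then $d(P,Q)=\delta_L$. For compact $K\subset\Pi$, the rows meeting $K$ have finite total weight, and $\sum_{T\in\mathcal P}\sup_{x\in K}e^{-d(x,T)}<\infty$.*

*Proof.* Lift $[P,Q]$ to an edge of $Z$. Its chain maps isometrically onto $L$. Pushing the chain slightly to the side on which its angles are $\pi$ gives a $g_+$-invariant line, which separates the holes in the same way as the axis of $g_+$. So the edges whose ends are separated by the axis are those that cross the chain, or leave it on that side. There is exactly one for each other row meeting $L$.

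Summing over a period, the right-hand side of (1) equals $d(P_0,P_2)=2d(P,Q)$. This gives the first statement.

A compact set is covered by finitely many triangles with vertices in $\mathcal P$, which gives the second. For the third, fix $P\in\mathcal P$ and sum along the rows through it:
$$
\sum_{T\ne P}e^{-d(P,T)}=\sum_{L\ni P}\frac2{e^{\delta_L}-1}=\sum_{L\ni P}\big(e^{w_L/2}-1\big)<\infty .
$$
The function $d(P,\cdot)$ is bounded on $K$, so the triangle inequality finishes the proof. ∎

### 5.2. An invariant

Call $x\in\Pi$ *generic* if it lies on no row. For generic $x$ and $T\in\mathcal P$, put
$$
u_T=2e^{-d(x,T)},\qquad v_T^\pm=\begin{pmatrix}e^{d(x,T)/2}\\ \pm e^{-d(x,T)/2}\end{pmatrix},\qquad N_+(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad N_-(u)=\begin{pmatrix}1&-u\\0&1\end{pmatrix}.
$$

Given distinct $P,Q\in\mathcal P$, rotate a line about $x$ from $P$ to $Q$ through the angle $\angle PxQ<\pi$. Strictly between its two extreme positions, it meets points of $\mathcal P$ one at a time. Each is either *in front*, meaning inside the angle, or *behind*, meaning inside the opposite angle. Give $T$ the factor $N_+(u_T)$ in the first case and $N_-(u_T)$ in the second. Let $\Phi$ be the product of these factors, with later ones on the left, and define
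$$
F_x(P,Q)=\det\big(v_Q^-,\ \Phi\,v_P^+\big).
$$

By Lemma 5.1, the finite subproducts are bounded locally uniformly in $x$, and inserting the factor of $T$ changes them by $O(u_T)$. So $\Phi$ exists as their limit. The matrix $\operatorname{diag}(1,-1)$ exchanges $v_T^\pm$ and conjugates each factor to its inverse, which shows that $F_x(P,Q)=F_x(Q,P)$.

Suppose $T_1,\dots,T_4$ are seen from $x$ in this order, within an angle less than $\pi$. Since $N_+(u_T)v_T^-=v_T^+$, the numbers $F_{ij}=F_x(T_i,T_j)$ are the pairwise determinants of four vectors. The Plücker relation gives
$$
F_{13}F_{24}=F_{12}F_{34}+F_{14}F_{23}. \tag{5}
$$

Let $\Omega(P,Q)$ be the open set of points $x$ off the line $PQ$ for which the segments $[x,P)$ and $[x,Q)$ avoid $\mathcal P$.

**Proposition 5.2.** *$F_x(P,Q)$ is constant on the generic points of each component of $\Omega(P,Q)$.*

*Proof.* Only countably many points lie on two rows. It therefore suffices to consider a segment $x(t)$, $0\le t\le1$, in $\Omega(P,Q)$ which avoids these points and has generic ends. Let $\varphi(t)=F_{x(t)}(P,Q)$ for generic $x(t)$, and let $\bar u_T$ be the supremum of $u_T$ on the segment.

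Between two generic times, the data defining $\varphi$ change in three ways.

- Each $d(x,T)$ changes by at most the total weight of the rows crossed.
- A factor for $T$ can appear or disappear, but only if the row $PT$ or $QT$ is crossed. The effect is $O(\bar u_T)$.
- The factors for $T$ and $T'$ can change order, but only if the row $TT'$ is crossed. The effect is $O(\bar u_T\bar u_{T'})$.

These bounds hold uniformly for finite subproducts and pass to the limit. Each row is crossed at most once. By Lemma 5.1, there is thus a finite measure $m$, carried by the crossing times, with $|\varphi(t)-\varphi(t')|\le m((t,t'))$.

We will show that the two one-sided limits of $\varphi$ agree at each crossing time. Cutting at finitely many times that carry all but $\epsilon$ of the mass of $m$ then gives $|\varphi(0)-\varphi(1)|\le\epsilon$, which proves the proposition.

Let the segment cross the row $L$ at $z$, and write $w=w_L$ and $\delta=\delta_L$. Draw $L$ horizontally, and let $x$ pass from just below $z$ to just above it. In the limit, $d(x,T)$ decreases by $w$ for $T$ above $L$, increases by $w$ for $T$ below $L$, and is unchanged for $T\in L$. Points off $L$ are met in the order in which they are seen from $z$.

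Put $E=\operatorname{diag}(e^{-w/2},e^{w/2})$, so that $EN_\pm(u)E^{-1}=N_\pm(e^{\pm w}u)$. For the directions whose front half points above $L$, the crossing conjugates the factors by $E$ and multiplies the vectors $v^\pm$ by $E$. For the directions pointing below $L$, the same holds with $E^{-1}$.

Let $u_+$ and $u_-$ be the limiting sums of the $u_T$ over the two halves of $L$. They are geometric series, and the two points of $\mathcal P\cap L$ adjacent to $z$ have $d$-distances from $z$ adding up to $\delta$. Since $d(x,T)\to d(z,T)+w/2$ on $L$,
$$
u_+u_-=\frac{4e^{-w}e^{-\delta}}{(1-e^{-\delta})^2}=\frac1{\cosh^2(\delta/2)}=1-e^{-w}. \tag{6}
$$

*Case 1: $P$ and $Q$ are on the same side of $L$.* Both vectors in the determinant are multiplied by the same matrix $E^{\pm1}$, so nothing changes.

*Case 2: $P$ is below $L$ and $Q$ is above.* The points of $L$ form one block in the product. Let $u_+$ correspond to the front half of $L$. Seen from below, the points behind come first, and the block is $N_+(u_+)N_-(u_-)$. Seen from above, the order is reversed. For suitable vectors $y_1,y_2$, the two limits are
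$$
\det\big(y_2,\ N_+(u_+)N_-(u_-)\,y_1\big)\qquad\text{and}\qquad\det\big(Ey_2,\ N_-(u_-)N_+(u_+)E^{-1}y_1\big).
$$
They agree because, by (6),
$$
E^{-1}N_-(u_-)N_+(u_+)E^{-1}=\begin{pmatrix}1&-u_-\\u_+&e^{-w}\end{pmatrix}=N_+(u_+)N_-(u_-).
$$

*Case 3: $P\in L$ and $Q$ is above.* Since $z\in\Omega(P,Q)$, the point $P$ is the first point of $\mathcal P$ on the front half of $L$. From below, no other point of $L$ is met. From above, one meets the rest of the front half and then the half behind. The limits are
$$
\det(y_2,\ v_P^+)\qquad\text{and}\qquad\det\big(Ey_2,\ N_-(u_-)N_+(u_+-u_P)\,v_P^+\big).
$$
Put $r=u_P/2$, so that $v_P^+$ is proportional to $(1,r)$. We have $u_+=2r/(1-e^{-\delta})=r(1+e^{w/2})$. By (6), $u_-re^{w/2}=1-e^{-w/2}$. Hence
$$
N_-(u_-)N_+(u_+-2r)\begin{pmatrix}1\\r\end{pmatrix}=N_-(u_-)\begin{pmatrix}1\\re^{w/2}\end{pmatrix}=E\begin{pmatrix}1\\r\end{pmatrix},
$$
and the limits agree.

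The remaining cases follow by exchanging $P$ and $Q$, or the two sides of $L$. ∎

**Lemma 5.3.** *Let $P,T$ lie on a row $L$, and let $x$ be generic. Suppose the closed triangle $xPT$ contains no point of $\mathcal P\setminus L$. Then $F_x(P,T)=2\cosh(\delta_L/2)$ if $P$ and $T$ are consecutive, and $F_x(P,T)=4\cosh^2(\delta_L/2)$ if exactly one point of $\mathcal P$ lies between them.*

*Proof.* Move $x$ inside the triangle toward $P$. Then move it around $P$, on the same side of $L$, toward a point of $L$ which is just beyond $P$ and on no other row. This path stays in $\Omega(P,T)$.

In the limit, only the points between $P$ and $T$ contribute factors, and $d(x,T)-d(x,P)\to d(P,T)$. In the first case the determinant is $2\cosh(\delta_L/2)$. In the second, with middle point $Q$, it is
$$
2\cosh\delta_L+u_Q\,e^{(d(x,P)+d(x,T))/2}=2\cosh\delta_L+2 .\qquad ∎
$$

### 5.3. Building the surface

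Choose an invariant geodesic triangulation of $\Pi$ with vertex set $\mathcal P$, for instance by subdividing the Delaunay tessellation. It descends to an ideal triangulation of $\Sigma$.

By Penner [Pe], any positive numbers on its edges are the lambda lengths of a cusped structure decorated with horocycles. Here $\lambda=e^{s/2}$, where $s$ is the signed distance between two horocycles. Lambda lengths satisfy the Ptolemy relation, which has the form (5), for any four holes in cyclic order. Let $X$ be the structure in which an edge along the row $L$ has $\lambda=2\cosh(\delta_L/2)$.

Fix a lift to $Z$ of a generic point $x$. Lifting the segment $[x,T]$ then assigns a hole $T^x$ to each $T\in\mathcal P$. Call a pair $(P,Q)$ *good at $x$* if
$$
F_x(P,Q)=\lambda(P^x,Q^x).
$$
Both sides are constant on the generic points of each component of $\Omega(P,Q)$.

*Claim: Let $y$ be an interior point of an edge $QR$ of the triangulation. Let $T\in\mathcal P$ be off the line $QR$, and suppose $[y,T)$ avoids $\mathcal P$. Then $(Q,T)$ and $(R,T)$ are good at all generic points near $y$.*

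*Proof of Claim.* We use induction on the number of edges crossed by $[y,T]$. Since $y\in\Omega(Q,T)\cap\Omega(R,T)$, it is enough to treat one generic $x$ near $y$. We take it on the side of $QR$ opposite to $T$.

Let $QRS$ be the triangle on the side of $T$. The quadrilateral $xQSR$ is convex and contains no other point of $\mathcal P$. By Lemma 5.3, the three pairs among $Q,R,S$ are good at $x$. If $T=S$, we are done.

Otherwise $[y,T]$ leaves the triangle at an interior point $y'$ of a side, say $QS$. By induction, $(Q,T)$ and $(S,T)$ are good near $y'$. The segment $[y,y']$ lies in $\Omega(Q,T)\cap\Omega(S,T)$, so these pairs are good at $x$. From $x$ one sees $Q,T,S,R$ in this order, within an angle less than $\pi$, and the four corresponding holes are in this cyclic order. Five of the six pairs are good. Comparing (5) with the Ptolemy relation shows that $(R,T)$ is good as well. ∎

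Let $P,T$ lie on a row $L$, with at most one point of $\mathcal P$ between them. Take an edge at $P$ that does not lie on $L$, and apply the claim at a point of it close to $P$. Lemma 5.3 then shows that every edge $[P,Q]$ of $Z$ lying over $L$ satisfies
$$
\lambda(P,Q)=2\cosh(\delta_L/2),\qquad\lambda(P,A_QP)=\lambda(P,Q)^2 .
$$
The horocyclic arc at $Q$ between $P$ and $A_QP$ has length $\lambda(P,A_QP)/\lambda(P,Q)^2=1$. This holds at every hole. With $\lambda=\lambda(P,Q)$, we may therefore normalize so that
$$
A_P=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad A_Q=\begin{pmatrix}1&0\\-\lambda^2&1\end{pmatrix}.
$$
Hence $2\cosh(\ell_X(\gamma_\mu)/2)=\lambda^2-2=2\cosh\delta_L$, that is, $\ell_X(\gamma_\mu)=l_\mu$. This proves Theorem 1.2. ∎

## 6. Closed surfaces and the decay of the weights

We begin with a standard escape estimate.

**Lemma 6.1.** *Let $K$ be a compact proper subset of $T^1X$. The set $K_t$ of vectors whose orbit stays in $K$ during $[0,t]$ has volume $O(e^{-\kappa t})$ for some $\kappa>0$.*

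*Proof.* Vectors that eventually leave $K$ are dense in every unstable horocycle. If $n\ge1$, use rays ending in holes. If $n=0$, use rays with dense orbit, a property that depends only on the endpoint.

By compactness, there are $t_0,s>0$ such that every unit unstable arc contains a subarc of length $s$ disjoint from $K_{t_0}$. Enlarge $t_0$ so that $q=e^{t_0}$ is an integer greater than $2/s$. If a unit arc is cut into $q$ equal pieces, one of them misses $K_{t_0}$, and the others flow to unit arcs in time $t_0$. So $K_{jt_0}$ meets each unit arc in measure at most $(1-1/q)^j$. Now apply Fubini's theorem. ∎

*Proof of Theorem 1.3.* All measured laminations lie in one compact set, so
$$
i(\sigma,\lambda)\le C\,\ell(\sigma)\,\ell(\lambda). \tag{7}
$$
Given the decay of the weights, the series therefore converges locally uniformly in $\lambda$. By density, it is enough to prove the identity for simple closed geodesics. For a pair of pants there is nothing to prove.

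*Surfaces with cusps or boundary.* Take all grades equal to $1$, and let each prime $\mu$ contribute $w(\mu)/2$ to the weight of $\gamma_\mu$. The identity follows from Theorem 1.1 and Lemma 3.4.

A prime orthogeodesic enters no cusp collar except at its ends. Otherwise a lift from $P$ to $Q$ would cross its image under some $A_T$, and Lemma 3.1 would give $T\in[P,Q]$. After truncation at the cusp collars, the prime orthogeodesics thus lie in one compact set. Let $|\mu|$ be the truncated length. Trigonometry in the pair of pants gives $c\asymp e^{|\mu|}$. Hence
$$
w(\mu)=O(e^{-|\mu|}),\qquad\ell(\gamma_\mu)=2|\mu|+O(1).
$$

Lift the primes with $t\le|\mu|<t+1$ so that they start in a fixed compact set. For each, consider the vectors based within distance $1$ of its start that point to within distance $1$ of its end. These sets have volume at least a constant times $e^{-t}$. They overlap boundedly, because a lift is determined by its two holes. Their orbits stay in a fixed compact set for time $t-O(1)$. By Lemma 6.1, there are $O(e^{(1-\kappa)t})$ such primes, and any $\varepsilon<\kappa/2$ will do.

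*Closed surfaces.* By Birman and Series [BS], the union of the simple complete geodesics is nowhere dense. Choose an embedded open disc $O$ disjoint from it. Let $Y\subset T^1X$ be a small transversal to the geodesic flow, lying over points near the center of $O$.

An orbit segment from $Y$ to $Y$ lifts to a segment from a lift $\tilde O$ to a translate $h\tilde O$. If $Y$ is small enough, the Anosov closing lemma shows that the axis of $h$ meets $\tilde O$. Let $\sigma$ be the closed geodesic of $h$, which need not be primitive.

The lifts of a simple closed geodesic $\gamma$ avoid both discs. So a lift crosses the segment if and only if it separates $\tilde O$ from $h\tilde O$. The same is true for a period of the axis. The segment therefore crosses $\gamma$ exactly $i(\sigma,\gamma)$ times.

Let $2\omega(\sigma)$ be the Liouville flux of the vectors of $Y$ whose first return segment yields $\sigma$. By ergodicity, almost every orbit is a union of first return segments. The flux of oriented geodesics through $\gamma$ is $2\ell(\gamma)$. By invariance of the flux,
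$$
2\ell(\gamma)=\sum_\sigma2\omega(\sigma)\,i(\sigma,\gamma).
$$
Finally, apply Lemma 6.1 to the complement of an open flow box over $Y$. The vectors with return time greater than $t$ have flux $O(e^{-\kappa t})$, and $\ell(\sigma)$ is at most the return time plus a constant. ∎

## 7. The shape of the length function

### 7.1. Intersection functions

Write $f_\sigma=i(\sigma,\cdot)$ on $C_\tau$. This function is homogeneous and takes integer values at integer points. It is also convex, by a theorem of Mirzakhani [Mi, Theorem A.1] (see also [EMM, §5] and [AH, Theorem B.1]). The case $n\ge1$ follows from the closed case by embedding $\Sigma$ in a closed surface.

Fix a ball $U$ with closure in $C_\tau$. By convexity and (7), the function $f_\sigma$ is $C\ell(\sigma)$-Lipschitz on $U$. The next lemma is a local form of Thurston's theorem on integral norms, and we follow the proof of de la Salle [dlS].

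**Lemma 7.1.** *On $U$, the function $f_\sigma$ is the maximum of finitely many integral linear forms of norm at most $C\ell(\sigma)$.*

*Proof.* Let $p\in C_\tau$ be an integer point. The directional derivative
$$
\psi_0(u)=\lim_{j\to\infty}\big(f_\sigma(jp+u)-jf_\sigma(p)\big)
$$
is sublinear on $\mathbb R^D$ and integer valued on $\mathbb Z^D$. It is at most $f_\sigma$, and $\psi_0(\pm p)=\pm f_\sigma(p)$.

Let $\psi_j$ be the directional derivative of $\psi_{j-1}$ at the $j$-th basis vector. It keeps all these properties, and it is linear on the span of the first $j$ basis vectors. So $\psi_D$ is an integral linear form supporting $f_\sigma$ along the ray through $p$. If this ray meets $U$, the form has norm at most $C\ell(\sigma)$. There are finitely many such forms, and rational rays are dense. ∎

### 7.2. Proof of Theorem 1.4

All statements are local, so we work in $U$.

*The Hessian.* The Hessian of each $f_\sigma$ is a positive semidefinite measure carried by finitely many rational hyperplanes. The series $\ell=\sum\omega(\sigma)f_\sigma$ converges in distributions. By positivity, the Hessians add up as measures. This proves part 1.

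*The order.* By the Lipschitz bound, Hölder's inequality and the decay of the weights, for every $\eta\in(0,1)$ we have
$$
\Delta(v,r)\le Cr\sum_{f_\sigma\text{ not linear on }B(v,r)}\omega(\sigma)\ell(\sigma)\le C_\eta\,r\,W_v(r)^{1-\eta}.
$$

Conversely, suppose $f_\sigma$ is not linear on $B(v,r)$. Let $m$ be an integral form supporting it at $v$. Some other integral form $m'$ supports it at a point of $B(v,r)$, and $|m'-m|\ge1$. So the nonnegative function $f_\sigma-m$ is at least $r/2$ on a ball of radius $r/4$ inside $B(v,2r)$.

The mean of $f_\sigma(v+h)+f_\sigma(v-h)-2f_\sigma(v)$ over $|h|\le2r$ is twice the mean of $f_\sigma-m$ over $B(v,2r)$. It is therefore at least $8^{-D}r$. Summing over $\sigma$ gives
$$
\Delta(v,2r)\ge8^{-D}\,r\,W_v(r).
$$
The two bounds prove part 2.

*Infinite order.* If $f_\sigma$ is not linear on $B(v,r)$, two of its forms agree somewhere in that ball. Their difference is an integral form $m$ with
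$$
0<|m|\le2C\ell(\sigma),\qquad|m(v)|\le r|m|. \tag{8}
$$
Suppose that $v$ lies on no rational hyperplane and that $|m(v)|\ge e^{-o(|m|)}$. Then the least value of $\ell(\sigma)$ allowed by (8) grows faster than any multiple of $\log(1/r)$. By the decay of the weights, $W_v(r)=O(r^N)$ for all $N$, so $\operatorname{ord}(v)=\infty$.

Any other $v$ lies on a rational hyperplane, or satisfies $|m(v)|\le e^{-|m|/j}$ for some integer $j$ and infinitely many $m$. The slab defined by one such $m$ is covered by $O(e^{(D-1)|m|/j})$ balls of radius $e^{-|m|/j}$. These points therefore form a set of dimension at most $D-1$, which proves part 3.

*Corners.* Suppose $\ell$ were linear on an open cone. The cone contains a simple closed curve $\alpha$. Take a simple closed curve $\beta$ crossing it, and let $\beta_j$ be the image of $\beta$ under $j$ Dehn twists about $\alpha$.

In Dehn–Thurston coordinates adapted to $\alpha$, the $\beta_j$ form an arithmetic progression. The change to train track coordinates is piecewise linear with finitely many pieces. So for large $j$, the $\beta_j$ form an arithmetic progression in our cone, and $\ell(\beta_j)$ is affine in $j$. This contradicts the strict convexity of length along a twist path [Ke].

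Thus in every ball some $f_\sigma$ of positive weight fails to be differentiable. As all terms are convex, $\ell$ fails to be differentiable at the same point. The open sets
$$
\{v:\ \Delta(v,r)>r^{1+1/j}\text{ for some }r<1/j\}
$$
contain all such points, so they are dense. On their intersection the order is $1$. This proves part 4.

*Intermediate orders.* Fix $a>0$, and call $v$ *heavy at scale $t$* if $W_v(t)>t^a$. For small $t$, this requires a curve of length $O(\log(1/t))$ to contribute to $W_v(t)$. By (8), $v$ then lies within $t$ of one of $O(\log^D(1/t))$ hyperplanes.

Put $\rho(s)=s/\log^{D+1}(1/s)$. Summing volumes over dyadic scales shows that, for small $s$, every ball of radius $s/2$ contains a point which is heavy at no scale $t\le4\rho(s)$.

Start with any small ball $B(v_0,s_0)$. Given $B(v_j,s_j)$, put $\rho_j=\rho(s_j)$ and choose such a point $u_j\in B(v_j,s_j/2)$. Consider the pairs $(v,s)$ with $|v-u_j|\le\rho_j$ and $s\le\rho_j$ for which $v$ is heavy at scale $s$. They exist by the proof of part 4. Choose $(v_{j+1},s_{j+1})$ among them, with $s_{j+1}$ more than half the supremum of $s$.

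The closed balls are nested and shrink to a point $v$. For $j\ge1$ we have $W_v(2s_j)>s_j^a$. In the other direction:

- If $s_{j+1}\le t\le\rho_j/2$, then $W_v(t)\le W_{v_{j+1}}(2t)\le(2t)^a$, by the choice of $s_{j+1}$.
- If $\rho_j/2\le t\le\rho_j$, then $W_v(t)\le W_{u_j}(3\rho_j)\le(6t)^a$.
- If $\rho_j\le t\le s_j$, the two previous bounds for $j-1$ give $W_v(t)\le W_v(s_j)\le(6s_j)^a=t^{a-o(1)}$.

By part 2, $\operatorname{ord}(v)=1+a$. Together with parts 3 and 4, this proves part 5. ∎

### 7.3. Final remarks

On a closed surface, the weights of Section 6 depend on the choice of a disc and a transversal. We do not know whether they can be replaced by an explicit function of lengths, as in Theorem 1.1. We also leave open whether Theorem 1.2 extends to surfaces with prescribed positive boundary lengths.
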